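# Sharp Interface Limit for the Cahn–Hilliard Equation with Boundary Contact at an Arbitrary Angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cahn–Hilliard equation with a wall energy in a bounded smooth domain in two or three dimensions, for interfaces that reach the wall. For every contact angle $\alpha\in(0,\pi)$ we prove that well-prepared solutions converge to the Mullins–Sekerka flow with that angle, for as long as this flow has a strong solution. The zero level sets converge in $C^1$ up to the wall, the chemical potentials stay bounded in $H^1$, and we obtain an algebraic rate. The main tool is a refined spectral estimate for the Allen–Cahn operator linearized at the exact solution. No higher order expansion at the contact line is needed.

## 1 Introduction and Main Result

When a binary mixture separates in a container, the interface between the phases usually ends on the wall, at an angle fixed by the wetting properties of the wall. Diffuse interface models describe this by a transition layer of width $\varepsilon$ and a boundary energy. Sharp interface models use a moving hypersurface and Young's law. This paper relates the two descriptions when the motion is driven by bulk diffusion.

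Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded smooth domain with outer normal $N$, and let $\alpha\in(0,\pi)$. We consider
$$\partial_tc_\varepsilon=\Delta\mu_\varepsilon,\qquad \mu_\varepsilon=-\varepsilon\Delta c_\varepsilon+\varepsilon^{-1}f'(c_\varepsilon)\qquad\text{in }\Omega\times(0,\infty),\tag{1.1}$$
$$\partial_N\mu_\varepsilon=0,\qquad \varepsilon\partial_Nc_\varepsilon+g'(c_\varepsilon)=0\qquad\text{on }\partial\Omega\times(0,\infty),\tag{1.2}$$
with $c_\varepsilon(0)=c_{0,\varepsilon}$. Here $f=\frac12p^2$ with $p(c)=1-c^2$, and $g(c)=-\cos\alpha\,(c-c^3/3)$ for $|c|\le2$. We extend $g$ to a smooth function with $g,g',g''$ bounded. The extension plays no role, since our solutions satisfy $|c_\varepsilon|<2$. For $\alpha=\pi/2$ and $g=0$, (1.2) is the usual Neumann condition. The system is the $H^{-1}$ gradient flow of
$$E_\varepsilon(c)=\int_\Omega e+\int_{\partial\Omega}g(c),\qquad e=\tfrac\varepsilon2|\nabla c|^2+\tfrac1\varepsilon f(c).$$

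The expected limit is the Mullins–Sekerka flow with contact angle $\alpha$:
$$\Delta\mu=0\ \text{ in }\Omega\setminus\Gamma_t,\qquad\partial_N\mu=0\ \text{ on }\partial\Omega,\tag{1.3}$$
$$2V=-[\![\partial_n\mu]\!],\qquad2\mu=\sigma H\qquad\text{on }\Gamma_t,\tag{1.4}$$
$$n\cdot N=\cos\alpha\qquad\text{on }\partial\Gamma_t.\tag{1.5}$$
The normal $n$ points into the phase $\Omega^+(t)$. The normal velocity $V$ and the jump are taken in the direction of $n$, $H=-\operatorname{div}_{\Gamma_t}n$, and $\sigma=\int_{-1}^1p=\frac43$.

For closed interfaces the limit was derived formally by Pego [23] and proved by Alikakos, Bates and Chen [6]. Their proof combines the method of de Mottoni and Schatzman [15] with Chen's spectral estimate [10], and requires the interface to stay away from $\partial\Omega$. Chen [11] proved global convergence to a varifold solution. As Hensel and Stinson [20] point out, that solution concept does not encode the contact angle, and the conditional result of Le [21] excludes boundary contact. Weak solutions of (1.3)–(1.5) were constructed in [20]. The weak-strong uniqueness theorem of Fischer, Hensel, Laux and Simon [16] concerns strong solutions without contact. For $\alpha=\pi/2$, strong well-posedness was shown by Abels, Rauchecker and Wilke [5].

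For the Allen–Cahn equation, convergence with a contact angle is due to Abels and Moser [3] and Hensel and Moser [19]. For the Cahn–Hilliard equation, the $\Gamma$-limit of the energy is known from Modica [22], and a recent formal derivation of the dynamics is given by Fu, Gao and Liu [17]. We know of no convergence theorem for strong solutions with contact on a curved wall, even for $\alpha=\pi/2$. One obstacle is that $\mu$ solves an elliptic problem in a wedge. It cannot be expected to be smooth at the contact line, whereas the expansion in [6] uses many derivatives.

We therefore work with little regularity. An *interface* is a compact $C^1$ hypersurface $\Gamma\subset\overline\Omega$ with $\partial\Gamma=\Gamma\cap\partial\Omega$, transversal to $\partial\Omega$, whose two sides are phases $\Omega^\pm$ partitioning $\Omega\setminus\Gamma$. We write $\chi=\pm1$ on $\Omega^\pm$. A vector field is *tangential* if it is tangent to $\partial\Omega$. The energy and its first variation along a tangential field $X$ are
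$$\mathcal E(\Gamma)=\sigma\mathcal H^{d-1}(\Gamma)+\int_{\partial\Omega}g(\chi),\qquad\mathcal E'_\Gamma(X)=\sigma\int_\Gamma\operatorname{div}_\Gamma X+\int_{\partial\Omega}g(\chi)\operatorname{div}_{\partial\Omega}X .$$

**Definition 1.1.** A *strong solution* of (1.3)–(1.5) on $[0,T]$ consists of interfaces $\Gamma_t$, continuous in $t$ with respect to $C^1$, a function $\mu\in L^\infty(0,T;H^1(\Omega))$, and a velocity $V$ with $\int_0^T\|V\|_{L^2(\Gamma_t)}^3\,dt<\infty$, such that
$$\frac d{dt}\int_\Omega\chi w=-\int_\Omega\nabla\mu\cdot\nabla w=-2\int_{\Gamma_t}Vw\qquad\text{for all }w\in H^1(\Omega)\tag{1.6}$$
in $\mathcal D'(0,T)$, and, for almost every $t$,
$$\mathcal E'_{\Gamma_t}(X)=\int_\Omega\chi\operatorname{div}(\mu X)\qquad\text{for all smooth tangential }X.\tag{1.7}$$

**Definition 1.2.** A family or sequence $c_\varepsilon\in H^3(\Omega)$, $\varepsilon\to0$, with $\varepsilon\partial_Nc_\varepsilon+g'(c_\varepsilon)=0$ is *well prepared* for an interface $\Gamma$ if:

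* $E_\varepsilon(c_\varepsilon)+\|\nabla\mu_\varepsilon\|_{L^2}$ is bounded;
* $\|c_\varepsilon\|_\infty\to1$, and $c_\varepsilon\to\chi$ uniformly on compact subsets of $\overline\Omega\setminus\Gamma$;
* $\|\varepsilon\nabla c_\varepsilon-p(c_\varepsilon)n\|_\infty\to0$ for a continuous extension $n$ of the normal.

Let $\|\cdot\|_{-1}$ be the norm of $H^1(\Omega)'$. Our main result is the following.

**Theorem 1.3.** *Let $(c_{0,\varepsilon})$ be well prepared for an interface $\Gamma_0$ with indicator $\chi_0$, and put $m_\varepsilon=\int_\Omega(c_{0,\varepsilon}-\chi_0)$. Then a strong solution starting from $\Gamma_0$ exists for some positive time. If $(\Gamma_t,\mu)$ is any such solution on an interval $[0,T_0]$, there are $C,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$,*
$$\sup_{0\le t\le T_0}\|\mu_\varepsilon(t)\|_{H^1(\Omega)}\le C,\tag{1.8}$$
$$\sup_{0\le t\le T_0}\|c_\varepsilon-\chi\|_{-1}^2+\int_0^{T_0}\|c_\varepsilon-\chi\|_{L^1}^2\,dt\le C\big(\|c_{0,\varepsilon}-\chi_0\|_{-1}^2+|m_\varepsilon|+\varepsilon|\log\varepsilon|^4\big).\tag{1.9}$$
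*The sets $\{c_\varepsilon(t)=0\}$ are interfaces and converge to $\Gamma_t$ in $C^1$ up to the wall, uniformly in $t\in[0,T_0]$. Moreover, (1.5) holds pointwise, $E_\varepsilon(c_\varepsilon(t))\to\mathcal E(\Gamma_t)$ for every $t$, and $\nabla\mu_\varepsilon\to\nabla\mu$ in $L^2(\Omega\times(0,T_0))$.*

**Remark 1.4.** Every $C^\infty$ interface satisfying (1.5) has well-prepared data with $\|c_{0,\varepsilon}-\chi_0\|_{-1}\le C\varepsilon$; see Appendix A. For these data the error is $O(\varepsilon^{1/2}|\log\varepsilon|^2)$. We do not claim that this rate is optimal, and we say nothing about the flow after a singularity.

Our starting point is the scheme of Abels and Mumtaz [4], which builds on [1, 2]. There the reference profile is shifted by a height function that depends on the exact solution. The error is split into a multiple of the derivative of the profile and a remainder, and a refined spectral estimate controls both parts in an $\varepsilon$-dependent norm.

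Here the exact solution determines the whole height function, which is the graph of its zero set. The derivative of the profile is replaced by a positive function $\Phi$ built from the exact solution. The resulting spectral estimate holds for every contact angle and uses only a Lipschitz bound on the zero set and an $H^1$ bound on the chemical potential. Applied to $\partial_tc_\varepsilon$, it propagates the $H^1$ bound. An elliptic argument then recovers the Lipschitz bound.

Several other ingredients are borrowed. Differential inequalities for the dissipation of the sharp interface flow appear in [13]. We use the Liouville argument of [7, 8], Hamiltonian identities as in [18], and hole filling [24].

Section 2 contains the coordinates, the remainder estimates and the spectral estimate. Section 3 shows that the zero set solves the Gibbs–Thomson and Young laws approximately. Theorem 1.3 is proved in Section 4, and the initial values are constructed in Appendix A.

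## 2 Preliminaries

### 2.1 Coordinates

A *collar* is a smooth embedding of $\Sigma\times[-3,3]$ into $\overline\Omega$, with coordinates $(y,z)$. Here $\Sigma$ is a compact $(d-1)$-manifold, exactly the points with $y\in\partial\Sigma$ lie on $\partial\Omega$, and $\{z=0\}$ is an interface whose phases lie on the sides $\pm z>0$. We extend $z$ by $\pm3$ outside the collar and write $dx=J\,dy\,dz$. We fix a smooth multiple $\xi$ of $\partial_z$, supported in $|z|<3$ and equal to $\partial_z$ for $|z|\le2$. The symbols $\int dz$ and $\sup_z$ refer to $z\in[-3,3]$ at fixed $y$.

Every interface is a graph $z=h(y)$ with $h\in C^1(\Sigma)$ and $|h|<\frac12$ in some collar. To see this, flow a smooth $C^1$-approximation of it along a transversal tangential field. Convergence of interfaces in $C^1$ means convergence of such height functions.

For graphs with $|h|<2$ we have $d\mathcal H^{d-1}=J\,dy/(n\cdot\xi)$ and
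$$\mathcal E(\Gamma)=\int_\Sigma A(y,h,\nabla h)\,dy+\int_{\partial\Sigma}A_0(y,h)+\text{const}.\tag{2.1}$$
The functions $A,A_0$ are smooth, and $A$ has a positive definite Hessian in its last argument. The natural boundary condition of (2.1) is (1.5). Put $\mathcal E'(h)\eta=\mathcal E'_\Gamma(\eta(y)\xi)$. If $h_1,h_2$ have bounded gradients and $\eta=h_1-h_2$, convexity and the trace inequality give
$$\big(\mathcal E'(h_1)-\mathcal E'(h_2)\big)\eta\ge c_1\|\eta\|_{H^1(\Sigma)}^2-C\|\eta\|_{L^2(\Sigma)}^2\tag{2.2}$$
with $c_1>0$. Equation (1.7) implies
$$\mathcal E'(h)\eta+2\int_\Sigma(\mu J)|_{z=h}\,\eta\,dy=0\qquad\text{for all }\eta\in H^1(\Sigma).\tag{2.3}$$

### 2.2 Function Spaces and Basic Identities

We write $\lesssim$ for $\le C$ and $\|\cdot\|_q$ for $L^q$ norms. Since $d\le3$,
$$\big\|\sup\nolimits_z|v|\big\|_{L^4(\Sigma)}^2+\Big\|\int v^2dz\Big\|_{L^4(\Sigma)}\lesssim\|v\|_{H^1(\Omega)}^2,\qquad\|b\|_{L^4(\Sigma)}^2\lesssim\|b\|_{L^2(\Sigma)}\|b\|_{H^1(\Sigma)}.\tag{2.4}$$
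The first bound follows from $\sup_zv^4\lesssim\int(v^4+|v|^3|\partial_zv|)\,dz$, from $H^1(\Omega)\subset L^6$, and from $(\int v^2dz)^{1/2}\in H^1(\Sigma)\subset L^8$.

**Lemma 2.1.** *Let $\Gamma$ be a graph with $|h|\le2$ and $|\nabla h|\le M$. Let $\mathcal N$ be the Neumann function of $\Omega$, and $SV=\int_\Gamma\mathcal N(\cdot,x')V(x')$. Then $\|\sup_{z\ne h(y)}|\nabla SV|\|_{L^2(\Sigma)}\le C(M)\|V\|_{L^2(\Gamma)}$.*

*Proof.* Split $\mathcal N$ into the fundamental solution and a remainder $\mathcal N_0$. By [14] and the method of rotations, the maximal truncated singular integral with kernel $(x-x')/|x-x'|^d$ is bounded on $L^2$ of a Lipschitz graph. The bound depends only on the Lipschitz constant. Locally $\Gamma$ is part of such a graph. The distance from $(y,z)$ to $\Gamma$ is comparable to its distance to $(y,h(y))$. So the first part of $\nabla SV(y,z)$ is dominated by this maximal operator and the Hardy–Littlewood maximal function at $(y,h(y))$.

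The classical bound $|\nabla_x\mathcal N|\lesssim|x-x'|^{1-d}$ and the maximum principle for the harmonic function $\nabla_x\mathcal N_0$ give
$$|\nabla_x\mathcal N_0|\lesssim\big(|x-x'|+\operatorname{dist}(x',\partial\Omega)\big)^{1-d}.$$
In a boundary chart $\Sigma=\{y_1\ge0\}$ this is $\lesssim(|y-y'|+y_1+y_1')^{1-d}$. Integration along $\partial\Sigma$ leaves the kernel $(y_1+y_1')^{-1}$, which is bounded on $L^2$ by Hilbert's inequality. ∎

The second variation of $E_\varepsilon$ at $c$ is
$$Q(u,v)=\int_\Omega\big(\varepsilon\nabla u\cdot\nabla v+\varepsilon^{-1}f''(c)uv\big)+\int_{\partial\Omega}g''(c)uv .$$
For fixed $\varepsilon$, the functional $E_\varepsilon+C_\varepsilon\|\cdot\|_{-1}^2$ is uniformly convex on $H^1$. By the theory of monotone operators [9], data as in Definition 1.2 therefore give a unique global solution. It is locally Lipschitz in $(H^1)'$, has a right derivative at every time, and is locally bounded in $H^3$. In particular it is continuous in time with values in $C^1(\overline\Omega)$. Difference quotients in time show that $\partial_tc\in L^2_{\rm loc}([0,\infty);H^1)$ and that
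$$\frac d{dt}E_\varepsilon(c)=-\|\nabla\mu\|_2^2,\qquad\frac d{dt}\|\nabla\mu\|_2^2=-2Q(\partial_tc,\partial_tc),\tag{2.5}$$
with both functions absolutely continuous. Finally, multiplying the equation for $\mu$ by $X\cdot\nabla c$, with $X$ tangential, gives
$$\int_\Omega(eI-\varepsilon\nabla c\otimes\nabla c):\nabla X+\int_{\partial\Omega}g(c)\operatorname{div}_{\partial\Omega}X=\int_\Omega c\operatorname{div}(\mu X).\tag{2.6}$$

### 2.3 Layers and Remainder Terms

Fix $\beta\in(0,\frac14)$ with $(1+\beta)|\cos\alpha|<1-3\beta$.

**Definition 2.2.** Fix a collar and $\Lambda\ge1$. A function $c\in H^3(\Omega)$ with $\varepsilon\partial_Nc+g'(c)=0$ and chemical potential $\mu$ is a *$\Lambda$-layer* if:

1. $|c|\le1+\beta$, and $\pm c>1-\beta$ where $\pm z\ge1$;
2. $\varepsilon\partial_zc\ge1/\Lambda$ on the *core* $\mathcal C=\{|c|\le1-\beta\}$;
3. $E_\varepsilon(c)+\|\nabla\mu\|_2\le\Lambda$.

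Until the end of Section 3, $c$ is a $\Lambda$-layer and $\varepsilon$ is small. Constants, and the smallness of $\varepsilon$, depend only on $\Omega$, $g$, the collar and $\Lambda$. Each $z$-line meets each level $\tau\in[-1+\beta,1-\beta]$ exactly once, at $z=h(y,\tau)$. We put
$$h=h(\cdot,0),\qquad\Gamma=\{c=0\},\qquad\chi=\operatorname{sgn}c,\qquad s=z-h(y).$$
Then $|s|\le\Lambda\varepsilon$ on $\mathcal C$.

We shall use the linear problem
$$-\varepsilon^2\Delta v+bv=F\ \text{ in }\Omega,\qquad\varepsilon\partial_Nv+b_0v=F_0\ \text{ on }\partial\Omega,\tag{2.7}$$
where $4(1-3\beta)\le b\le C$ and $|b_0|\le2(1+\beta)|\cos\alpha|$. We have $\int_{\partial\Omega}v^2\le2\int_\Omega|v||\nabla v|+C\int_\Omega v^2$. By the choice of $\beta$, the form of (2.7) therefore controls $\int_\Omega(\varepsilon^2|\nabla v|^2+v^2)$. Let $k(x)=\varepsilon^{-d}e^{-4\kappa|x|/\varepsilon}$ with a small fixed $\kappa>0$. Testing with $k(\cdot-x)v$ gives
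$$\int_\Omega k(\cdot-x)v^2\lesssim\int_\Omega k(\cdot-x)F^2+\varepsilon\int_{\partial\Omega}k(\cdot-x)F_0^2 .\tag{2.8}$$
By *local estimates* we mean the interior and boundary $W^{2,q}$ estimates on unit balls in the stretched variable $x/\varepsilon$. Put
$$\gamma=\varepsilon^{-1}e^{-\kappa\operatorname{dist}(\cdot,\Gamma)/\varepsilon}.$$

**Lemma 2.3.** *We have $\|\mu\|_{H^1}\lesssim1$ and $|\nabla h|\lesssim1$. In the stretched variable, $c$ is locally bounded in $W^{2,6}$. There is a function $\omega_0$ with $\|\omega_0\|_{H^1}\lesssim1$, $1\le\omega_0\lesssim\varepsilon^{-1/2}$ and $\int\omega_0^2\,dz\lesssim\varepsilon^{-2/3}$, such that*
$$|\nabla c|+\varepsilon^{-1}|c-\chi|\lesssim\gamma+\omega_0.\tag{2.9}$$
*In particular $e\lesssim\gamma+1$, $\int\gamma\,dz\lesssim1$ and $\|c-\chi\|_{-1}\lesssim\varepsilon$.*

*Proof.* The energy bound gives $\|c-\chi\|_2\lesssim\varepsilon^{1/2}$. Hence $\int c\operatorname{div}\xi=-2\int_\Sigma J|_{z=h}+O(\varepsilon^{1/2})$ stays away from zero, and (2.6) with $X=\xi$ bounds the mean of $\mu$. The stretched function $\varepsilon\mu$ is then $O(\varepsilon^{1/2})$ in $L^6$. Local estimates bound $c$ first in $W^{1,6}$ and then in $W^{2,6}$. Thus $\varepsilon|\nabla c|\lesssim1$, and $|\nabla h|\lesssim1$.

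Extend $\mu$ to $H^1(\mathbb R^d)$ and set $\omega_0^2=1+k*(\mu^2+\varepsilon^2|\nabla\mu|^2)$. Differentiate $\mu^2$ in the first convolution and $k$ in the second. This gives $|\nabla\omega_0|^2\lesssim k*|\nabla\mu|^2$, so $\omega_0$ is bounded in $H^1(\Omega)\subset L^6$. It changes by at most a bounded factor over distances $\varepsilon$. Hence $\omega_0^6\lesssim\varepsilon^{-d}$ and $\int\omega_0^6\,dz\lesssim\varepsilon^{1-d}$, which give the stated bounds. By Sobolev's inequality, $\omega_0(x)$ dominates the $L^6$ average of $\mu$ on $B_{2\varepsilon}(x)$.

Let $v=c-\Theta(c)$, where $\Theta$ is smooth and $\Theta(c)=\pm1$ for $\pm c\ge\frac12$. Outside the core,
$$v=c-\chi,\qquad f'(c)=2|c|(1+|c|)v,\qquad g'(c)=\cos\alpha\,(c+\chi)v.$$
Taking $b=4$ and $b_0=0$ on the core, we see that $v$ solves (2.7) with $|F|\lesssim1_{\mathcal C}+\varepsilon|\mu|$ and $|F_0|\lesssim1_{\mathcal C}$. Now (2.8) and local estimates give (2.9) at distance at least $2\varepsilon$ from $\mathcal C$. Elsewhere (2.9) follows from $\varepsilon|\nabla c|\lesssim1$. The last claims follow from (2.9) and (2.4). ∎

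A smooth tangential field $Y$ has *scale* $r\in[\varepsilon,1]$ if $|\nabla^jY|\lesssim r^{-j}$ for $j\le2$. We write $Yc=Y\cdot\nabla c$. Differentiating the equation for $\mu$ and the boundary condition along $Y$, we obtain
$$Q(Yc,v)=\int_\Omega v\,Y\mu+\varepsilon R_Y(v),\tag{2.10}$$
where
$$R_Y(v)=-\int_\Omega(2\nabla Y:\nabla^2c+\Delta Y\cdot\nabla c)\,v+\int_{\partial\Omega}([N,Y]c)\,v$$
and $N$ is extended smoothly.

Let $K=8\cdot1_{\mathcal C}$ and $B(u,v)=Q(u,v)+\varepsilon^{-1}\int Kuv$. Then $\varepsilon B$ is the form of a problem (2.7), so $B$ is coercive. Define $\Phi_Y$ and $\psi_Y$ by
$$B(\Phi_Y,v)=\varepsilon^{-1}\int_\Omega K\,(Yc)\,v\quad\text{for all }v\in H^1(\Omega),\qquad\psi_Y=Yc-\Phi_Y,$$
and put $\Phi=\Phi_\xi$. It follows that
$$Q(\Phi_Y,v)=\varepsilon^{-1}\int_\Omega K\psi_Yv,\qquad B(\psi_Y,v)=\int_\Omega v\,Y\mu+\varepsilon R_Y(v).\tag{2.11}$$

**Lemma 2.4.** *We have $\Phi_Y,\psi_Y\in C^1(\overline\Omega)$ and $H^2(\Omega)$, respectively. Moreover $\Phi>0$ on $\overline\Omega$, $\Phi\gtrsim\varepsilon^{-1}$ on $\mathcal C$, and $|\Phi_Y|\lesssim\Phi$. For some $\omega$ with $\|\omega\|_{H^1}\lesssim1$,*
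$$|\Phi_Y|+\varepsilon|\nabla\Phi_Y|\lesssim\gamma,\qquad|\psi_Y|\lesssim\varepsilon^{-1/2}+r^{-1},\qquad|\psi_Y|+\varepsilon|\nabla\psi_Y|\lesssim\omega+r^{-1}.\tag{2.12}$$

*Proof.* The first bound in (2.12) follows from (2.8) and local $W^{2,6}$ estimates.

Split $\psi_Y=\psi^1+\psi^2$ according to the two terms on the right of (2.11). The function $\psi^1$ solves (2.7) with $F=\varepsilon Y\mu$ and $F_0=0$. Coercivity and local $H^2$ estimates give
$$\|\psi^1\|_2+\varepsilon\|\nabla\psi^1\|_2+\varepsilon^2\|\nabla^2\psi^1\|_2\lesssim\varepsilon.$$
So $|\psi^1|\lesssim\varepsilon^{1-d/2}\le\varepsilon^{-1/2}$, and $\omega=|\psi^1|+\varepsilon|\nabla\psi^1|$ is bounded in $H^1$. For $\psi^2$, Lemma 2.3 shows that the stretched data $F$ and $F_0$ are locally $O(1/r)$ in $L^6$ and $W^{1,6}$, respectively. Hence $|\psi^2|+\varepsilon|\nabla\psi^2|\lesssim1/r$.

Testing with negative parts shows that the solution operator of $B$ preserves order. Since $K|Yc|\lesssim K\,\xi c$, we obtain $|\Phi_Y|\lesssim\Phi$. On the core, $\Phi=\xi c-\psi_\xi\gtrsim\varepsilon^{-1}$. Strict positivity follows from the strong maximum principle and Hopf's lemma. ∎

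Each argument below involves at most $d$ fields at a time. We let $\omega$ denote the sum of the corresponding functions, of $\omega_0$, and of $|\mu|$. Put
$$a(y)=\sup\nolimits_z\omega+\int\omega^2\,dz,\qquad a_r=a+r^{-1}.$$
By (2.4),
$$\|a\|_{L^4(\Sigma)}\lesssim1,\qquad\int(\gamma+\omega)\,\omega\,dz\lesssim a.\tag{2.13}$$

For a function $W$ on $\Omega$, let $\overline W(y)$ be the mean of $W(y,h(y,\tau))$ over $|\tau|\le1-\beta$. Fix a cutoff $\zeta$ supported in $(-1,1)$ with $\zeta=1$ on $[-\frac12,\frac12]$. Put
$$\widehat W=\zeta(s)\overline W(y),\qquad d\nu=\varepsilon\Phi^2\,dx .$$
Since $|\nabla_yh(y,\tau)|\lesssim1$ and $\partial_\tau h\sim\varepsilon$,
$$|\nabla\overline W|\lesssim\overline{|\nabla W|},\qquad|W-\overline W|\lesssim\varepsilon\overline{|\nabla W|}\ \text{ on }\mathcal C,\qquad\int_\Sigma\overline{|W|}\lesssim\int_\Omega|W|\,d\nu.\tag{2.14}$$

### 2.4 Spectral Estimate

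The following lemma contains the cancellation on which the paper rests.

**Lemma 2.5.** *Let one of the fields $Y,Y'$ be $\xi$, and let the other have scale $r$. Then for all $W\in C^1(\overline\Omega)$,*
$$\Big|Q(\Phi_Y,\Phi_{Y'}W)-\int_\Omega\widehat W\,\Phi_{Y'}\,Y\mu\Big|\lesssim\int_\Sigma\big(a_r\overline{|\nabla W|}+a_r^2\,\overline{|W|}\big).$$

*Proof.* Call a term *admissible* if it is bounded by the right-hand side. By the trace inequality in $W^{1,1}(\Sigma)$, the term $r^{-1}\int_{\partial\Sigma}|\overline W|$ is admissible. Write $\psi=\psi_Y$, $\psi'=\psi_{Y'}$ and $\Phi'=\Phi_{Y'}$.

*Step 1.* By (2.11), $Q(\Phi_Y,\Phi'W)=\varepsilon^{-1}\int K\psi\Phi'W$. By (2.12) and (2.14), replacing $W$ by $\widehat W$ costs at most $C\int_\Sigma a_r\overline{|\nabla W|}$. Replacing then $\Phi'$ by $Y'c$ costs at most $C\int_\Sigma a_r^2|\overline W|$. By the definition of $\Phi'$, what remains is
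$$B(\Phi',\psi\widehat W)=B(\psi,\Phi'\widehat W)+\varepsilon\int_\Omega(\psi\nabla\Phi'-\Phi'\nabla\psi)\cdot\nabla\widehat W .$$
The last integral is at most $C\int\gamma\,a_r|\nabla\widehat W|$, so it is admissible. By (2.11),
$$B(\psi,\Phi'\widehat W)=\int_\Omega\widehat W\Phi'\,Y\mu+\varepsilon R_Y(\widehat W\,Y'c)-\varepsilon R_Y(\widehat W\psi').$$

*Step 2.* In the first remainder we use the identity
$$2\,\partial_{ij}c\,\partial_lc=\partial_i(\partial_jc\,\partial_lc)+\partial_j(\partial_ic\,\partial_lc)-\partial_l(\partial_ic\,\partial_jc)$$
and integrate by parts. Since $\varepsilon|\nabla c|^2\lesssim\gamma+1$,
$$\varepsilon|R_Y(\widehat W\,Y'c)|\lesssim\int_\Omega(\gamma+1)\Big(\frac{|\nabla\widehat W|}r+\frac{|\widehat W|}{r^2}\Big)+\frac1r\int_{\partial\Omega}(\gamma+1)|\widehat W|.$$
This is admissible.

*Step 3.* In the second remainder we move one derivative off $\nabla^2c$. Because one of the fields is $\xi$, (2.12) gives
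$$|\nabla^jY|\,(|\psi'|+\varepsilon|\nabla\psi'|)\lesssim r^{-j}\omega\quad(j=1,2),\qquad(1+|\nabla Y|)\,|\psi'|\lesssim r^{-1}\varepsilon^{-1/2}.$$
With (2.9) and $\varepsilon\le r$ we find
$$\varepsilon|R_Y(\widehat W\psi')|\lesssim\frac1r\int_\Omega(\gamma+\omega)\,\omega\,\big(|\widehat W|+\varepsilon|\nabla\widehat W|\big)+\frac1r\int_{\partial\Omega}(\gamma+1)|\widehat W|.$$
This is admissible by (2.13). ∎

For $u\in H^1(\Omega)$ put
$$Z=u/\Phi,\qquad u^\perp=u-\widehat Z\Phi,\qquad\|u\|_{X_\varepsilon}^2=\int_\Omega|\nabla Z|^2\,d\nu+\|\overline Z\|_{L^2(\Sigma)}^2 .$$
This decomposition and norm correspond to those of [4, Section 2.4].

**Theorem 2.6.** *Let $G=\|\int\gamma|\nabla\mu|\,dz\|_{L^2(\Sigma)}$. For all $u\in H^1(\Omega)$ and $\ell\in[4\Lambda\varepsilon,\frac12]$,*
$$\|\overline Z\|_{H^1(\Sigma)}+\varepsilon^{-1/2}\|u^\perp\|_2\lesssim\|u\|_{X_\varepsilon},\tag{2.15}$$
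$$\|\overline Z\|_2\lesssim\ell\|u\|_{X_\varepsilon}+\ell^{-1/2}\|u\|_{-1},\tag{2.16}$$
$$Q(u,u)\ge\tfrac12\|u\|_{X_\varepsilon}^2-C(1+G)^3\|u\|_{-1}^2.\tag{2.17}$$

*Proof.* By density we may take $u\in C^1(\overline\Omega)$. For every $F\in C^1(\overline\Omega)$,
$$Q(\Phi F,\Phi F)=\int|\nabla F|^2\,d\nu+Q(\Phi,\Phi F^2),\tag{2.18}$$
and the same holds for $B$. We have $B(\Phi,\Phi F^2)=\varepsilon^{-1}\int K(\xi c)\Phi F^2\lesssim\varepsilon^{-2}\int_\Sigma\overline{F^2}$. Coercivity of $B$ therefore gives
$$\int F^2\,d\nu\lesssim\varepsilon^2\int|\nabla F|^2\,d\nu+\int_\Sigma\overline{F^2}.\tag{2.19}$$
The bound on $\overline Z$ in (2.15) follows from (2.14). The bound on $u^\perp$ follows from (2.14) and (2.19) with $F=Z-\widehat Z$.

Next test $u=\widehat Z\Phi+u^\perp$ with $w=\overline Z(y)(1-|s|/\ell)_+$. Since $\int\widehat Z\Phi w\gtrsim\|\overline Z\|_2^2$,
$$\|\overline Z\|_2^2\lesssim\|u\|_{-1}\big(\ell^{1/2}\|u\|_{X_\varepsilon}+\ell^{-1/2}\|\overline Z\|_2\big)+(\varepsilon\ell)^{1/2}\|u\|_{X_\varepsilon}\|\overline Z\|_2 .$$
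Young's inequality gives (2.16).

Finally, let $b=(\overline{Z^2})^{1/2}$. By (2.14), $\|b\|_{H^1}\lesssim\|u\|_{X_\varepsilon}$ and $\|b\|_2\le\|\overline Z\|_2+C\varepsilon\|u\|_{X_\varepsilon}$. Lemma 2.5 with $Y=Y'=\xi$ and $W=Z^2$, together with (2.13) and (2.4), yields
$$|Q(\Phi,\Phi Z^2)|\lesssim\|b\|_4\|u\|_{X_\varepsilon}+(1+G)\|b\|_4^2\lesssim\|b\|_2^{1/2}\|u\|_{X_\varepsilon}^{3/2}+(1+G)\|b\|_2\|u\|_{X_\varepsilon}.$$
By (2.18), $Q(u,u)\ge\frac34\|u\|_{X_\varepsilon}^2-C(1+G)^2\|b\|_2^2$. Now apply (2.16) with $\ell$ a small multiple of $(1+G)^{-1}$. This choice is allowed because $G\lesssim\varepsilon^{-1/2}\|\nabla\mu\|_2$. ∎

## 3 Construction of the Approximate Solutions

We take the zero set of a layer as an approximate solution of the static part of the limit system. The next theorem gives its accuracy and its compactness.

**Theorem 3.1.**

1. *For $\eta\in H^1(\Sigma)$ and smooth tangential $X$, every $\Lambda$-layer satisfies*
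$$\Big|\mathcal E'(h)\eta+2\int_\Sigma(\mu J)|_{z=h}\,\eta\Big|\lesssim\varepsilon^{1/2}|\log\varepsilon|^2\|\eta\|_{H^1},\tag{3.1}$$
$$|E_\varepsilon(c)-\mathcal E(\Gamma)|+\Big|\mathcal E'_\Gamma(X)-\int_\Omega c\operatorname{div}(\mu X)\Big|\le C(X)\,\varepsilon^{1/2}|\log\varepsilon|^2.\tag{3.2}$$
2. *Every sequence of $\Lambda$-layers $c_j$ with $\varepsilon_j\to0$ has a subsequence along which $h_j$ converges in $C^1(\Sigma)$. The limit interface satisfies (1.5), and the subsequence is well prepared for it.*

We first identify the profile at scale $\varepsilon$.

**Lemma 3.2.** *Let $c_j$ be $\Lambda$-layers with $\varepsilon_j\to0$, and let $x_j$ lie in the core of $c_j$. A subsequence of $c_j(x_j+\varepsilon_j\cdot)$ converges locally in $C^1$ to $\tanh(n\cdot x+b)$, for some unit vector $n$ and some $b\in\mathbb R$. If $\operatorname{dist}(x_j,\partial\Omega)\lesssim\varepsilon_j$, then $n\cdot N=\cos\alpha$.*

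*Proof.* By Lemma 2.3 a subsequence converges to a solution $U$ of $\Delta U=f'(U)$ on $\mathbb R^d$ or on a half-space. In the second case, $\partial_NU=\cos\alpha\,p(U)$ on the boundary. Let $\xi_0=\lim\xi(x_j)$, which is parallel to the boundary if there is one. The zero set of $U$ is a Lipschitz graph in direction $\xi_0$. By (2.9), $|U-\operatorname{sgn}U|+|\nabla U|$ decays exponentially with the distance from it. Thus $\int_{B_R}|\nabla U|^2\lesssim R^2$ for $R\ge1$.

Lemma 2.4 gives $\xi_0U\ge0$, and $\xi_0U\ge1/\Lambda$ on the zero set. So $\xi_0U>0$ up to the boundary. Let $Y_0$ be a constant vector, parallel to the boundary if there is one. The quotient $q=Y_0U/\xi_0U$ satisfies $\operatorname{div}((\xi_0U)^2\nabla q)=0$, with $\partial_Nq=0$ on the boundary. Hence
$$\int\vartheta^2(\xi_0U)^2|\nabla q|^2\le4\int|\nabla\vartheta|^2|Y_0U|^2$$
for every cutoff $\vartheta$. Logarithmic cutoffs show that $q$ is constant, as in [7, 8]. On $\mathbb R^d$, $U$ is therefore a monotone function of one variable, and the claim follows.

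On a half-space we obtain $U=U(x_1,x_2)$ on $\{x_1<0\}$, with $N=e_1$ and $\partial_2U>0$. The equation shows that
$$P_1=\int\partial_1U\,\partial_2U\,dx_2,\qquad P_2=\int\Big(\tfrac12(\partial_2U)^2-\tfrac12(\partial_1U)^2+f(U)\Big)dx_2$$
do not depend on $x_1$. As $x_1\to-\infty$, translates of $U$ centred on the zero set subconverge to an entire solution with the properties above. This limit is $\tanh(x_1\cos\theta+x_2\sin\theta)$ for some $\theta\in(0,\pi)$. Hence $P_1=\sigma\cos\theta$ and $P_2=\sigma\sin\theta$. At $x_1=0$ the boundary condition gives
$$P_1=\sigma\cos\alpha,\qquad P_2=\sigma\sin\alpha+\tfrac12\int\big(\partial_2U-\sin\alpha\,p(U)\big)^2dx_2 .$$
So $\theta=\alpha$, and $\partial_2U=\sin\alpha\,p(U)$ on the boundary. Thus $U$ has the same Cauchy data as a translate of $\tanh(x_1\cos\alpha+x_2\sin\alpha)$. The difference $w$ satisfies $|\Delta w|\lesssim|w|$ and vanishes by unique continuation. ∎

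Let $n(y)$ be the normal of $\Gamma$ at $(y,h(y))$, and define the defect $\delta\ge0$ by
$$\delta(y)^2=\int\Big(\varepsilon^{-1}|\varepsilon\nabla c-p(c)n(y)|^2+s^2e\Big)dz .$$
Use Lemma 3.2 for $|s|\le L\varepsilon$ and Lemma 2.3 for $|s|>L\varepsilon$, and then let $L\to\infty$. This shows that $\delta\lesssim1$ and that, uniformly over $\Lambda$-layers,
$$\sup|\varepsilon\nabla c-p(c)n(y)|\to0,\qquad\|c\|_\infty\to1,\qquad\sup\delta\to0\qquad\text{as }\varepsilon\to0.\tag{3.3}$$

**Lemma 3.3.** *The left-hand side of (3.2) is at most $C(X)(\|\delta\|_1+\varepsilon)$. Moreover,*
$$\Big|\mathcal E'(h)\eta+2\int_\Sigma(\mu J)|_{z=h}\,\eta\Big|\lesssim\int_\Sigma(\delta+\varepsilon)(|\eta|+|\nabla\eta|)+\varepsilon^{1/2}\|\eta\|_2.\tag{3.4}$$

*Proof.* By (2.9), $\int p(c)\partial_zc\,dz=\sigma+O(\varepsilon)$ and $\int e\,dz\lesssim1$. Replace $\varepsilon\nabla c$ by $p(c)n(y)$ and use the Cauchy–Schwarz inequality. With $n\cdot\xi$ evaluated on $\Gamma$, we get $\int|s|e\,dz\lesssim\delta$ and
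$$\int e\,dz=\frac\sigma{n\cdot\xi}+O(\delta+\varepsilon),\qquad\int\varepsilon\nabla c\otimes\nabla c\,dz=\frac{\sigma\,n\otimes n}{n\cdot\xi}+O(\delta+\varepsilon).$$
The integral of $e$ outside the collar is $O(\varepsilon)$. On the wall, $|g(c)-g(\chi)|\lesssim|c-\chi|^2\lesssim\varepsilon(\gamma+1)$. Inserting these facts into $E_\varepsilon$ and (2.6), and freezing $J\nabla X$ at $z=h$, proves the first claim.

For $X=\eta\xi$, the matrix $J\nabla X$ and its $z$-derivative are $O(|\eta|+|\nabla\eta|)$. Also $\operatorname{div}_{\partial\Omega}X=\eta\operatorname{div}_{\partial\Omega}\xi$, so the wall error is $\lesssim\varepsilon\|\eta\|_{W^{1,1}}$. Finally, $\operatorname{div}(\mu X)=\eta\operatorname{div}(\mu\xi)$ and $\int|c-\chi|^2dz\lesssim\varepsilon$. So replacing $c$ by $\chi$ on the right of (2.6) costs $C\varepsilon^{1/2}\|\eta\|_2$. ∎

Next we control the slope between the scales $\varepsilon$ and $1$. Let $\Sigma_\rho(y)$ be the coordinate cube of half-side $\rho$ about $y$, intersected with $\Sigma$. Near $\partial\Sigma$ we use charts in which $\Sigma=\{y_1\ge0\}$. All scales are below a small constant $r_0$ that depends on the atlas.

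**Lemma 3.4.** *Let $Y$ have scale $r$, and put $q=\Phi_Y/\Phi$. For any centre, let $I(\rho)=\int_{\{y\in\Sigma_\rho\}}\zeta(s)^2|\nabla q|^2\,d\nu$. There is $\theta>0$ such that*
$$I(2r)\lesssim r^{d-3},\qquad\rho^{3-d}I(\rho)\lesssim(\rho/r)^{2\theta}+(\varepsilon/\rho)^2\quad\text{for }\varepsilon\le\rho\le r.\tag{3.5}$$
*Consequently, let $c_j$ be $\Lambda$-layers, and let $\varepsilon_j/r_j\to0$ and $|y_j-y_j'|/r_j\to0$. Suppose that $\partial_{y_i}$ agrees on $\Sigma_{r_j}(y_j)\times[-2,2]$ with a field of scale $r_j$. Then $\partial_ih_j(y_j)-\partial_ih_j(y_j')\to0$.*

*Proof. Step 1: Equation for $q$.* For $W\in C^1(\overline\Omega)$,
$$\int\nabla q\cdot\nabla W\,d\nu=Q(\Phi_Y,\Phi W)-Q(\Phi,\Phi_YW).$$
Up to admissible terms, Lemma 2.5 turns this into $\int\widehat W(\Phi\,Y\mu-\Phi_Y\,\xi\mu)$. Replacing $\Phi,\Phi_Y$ by $\xi c,Yc$ costs $C\|a_r\overline W\|_2$. In the resulting integral we integrate by parts. There are no boundary terms, and the second derivatives of $c$ cancel. Therefore
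$$\Big|\int\widehat W(\xi c\,Y\mu-Yc\,\xi\mu)\Big|\lesssim\int|\mu||\nabla c|\big(|\nabla\widehat W|+r^{-1}|\widehat W|\big),$$
which is admissible by (2.9) and (2.13). Altogether,
$$\Big|\int\nabla q\cdot\nabla W\,d\nu\Big|\lesssim\int_\Sigma\big(a_r\overline{|\nabla W|}+a_r^2\overline{|W|}\big)+\|a_r\overline W\|_2 .$$

*Step 2: Caccioppoli inequality.* Recall that $|q|\lesssim1$. Let $\vartheta=\vartheta_0(y)\zeta(s)$, where $\vartheta_0$ is a cutoff between $\Sigma_{2\rho}$ and $\Sigma_{3\rho}$. Take $W=\vartheta^2(q-\lambda)$ with $|\lambda|\le\sup|q|$. Then
$$I(2\rho)\lesssim\int|\nabla\vartheta|^2(q-\lambda)^2\,d\nu+M^2+M,\qquad M=\|a_r\|_{L^2(\Sigma_{3\rho})}\lesssim\rho^{\frac{d-1}4}+\frac{\rho^{\frac{d-1}2}}r.\tag{3.6}$$
The contribution of $\zeta'$ is exponentially small in $1/\varepsilon$. With $\rho=r$ and $\lambda=0$ we obtain the first bound in (3.5). For $d=2$ it implies the second, with $\theta=\frac12$.

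*Step 3: Hole filling.* Let $d=3$ and $\varepsilon\le\rho\le r/4$. Let $\lambda$ be the mean of $\overline q$ over $\Sigma_{4\rho}\setminus\Sigma_\rho$. This set is a union of at most four overlapping rectangles, and Poincaré's inequality holds on it with constant $C\rho$. With (2.14),
$$\int_{\Sigma_{4\rho}\setminus\Sigma_\rho}\overline{(q-\lambda)^2}\lesssim\rho^2\big(I(4\rho)-I(\rho)\big).$$
Apply (2.19) to $F=\vartheta_1(y)\zeta(s)(q-\lambda)$, where $\vartheta_1$ is a cutoff supported in this set and equal to $1$ on $\Sigma_{3\rho}\setminus\Sigma_{2\rho}$. The derivatives of the cutoffs contribute $O(\varepsilon^2)$, so
$$\int F^2\,d\nu\lesssim\rho^2\big(I(4\rho)-I(\rho)\big)+\varepsilon^2 .$$
Now (3.6) gives
$$I(\rho)\le C\big(I(4\rho)-I(\rho)\big)+C(\varepsilon/\rho)^2+C(\rho/r)^{1/2}.$$
Adding $CI(\rho)$ to both sides and iterating proves (3.5).

*Step 4: Oscillation.* By Poincaré's inequality, the means of $\overline q$ over a cube of size $\rho$ and over a containing cube of size $2\rho$ differ by at most $C(\rho^{3-d}I(2\rho))^{1/2}$. Fix $L\ge1$ and sum over dyadic scales from $L\varepsilon_j$ to $\max\{L\varepsilon_j,|y_j-y_j'|\}$. By (3.5), the means over $\Sigma_{L\varepsilon_j}(y_j)$ and $\Sigma_{L\varepsilon_j}(y_j')$ differ by at most $C/L+o(1)$.

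On the core, $q=\partial_ic/\partial_zc+O(\varepsilon^{1/2}+\varepsilon/r)$ by (2.12). By Lemma 3.2, the two means therefore equal $-\partial_ih_j(y_j)+o(1)$ and $-\partial_ih_j(y_j')+o(1)$. Letting $L\to\infty$ finishes the proof. ∎

**Proof of Theorem 3.1.** *Ad 1.* By Lemma 3.3 it suffices to show $\|\delta\|_2^2\lesssim\varepsilon|\log\varepsilon|^4$. Choose $L\sim|\log\varepsilon|$ such that $\gamma\le1$ for $|s|\ge L\varepsilon$. By (2.9), each of the following contributes $O(\varepsilon)$ to $\|\delta\|_2^2$: the term $s^2e$, the region $|s|\ge L\varepsilon$, and a $C\varepsilon$-neighbourhood of $\partial\Sigma$.

Cover the rest of $\Sigma$ by Whitney cubes $P$ of dyadic sizes $r\in[\varepsilon,r_0]$. There are $O(r^{2-d})$ cubes of size $r$. It is enough to prove
$$\varepsilon^{-1}\int_{P^*}|\varepsilon\nabla c-p(c)n|^2\lesssim\varepsilon L^3r^{d-2},\qquad P^*=\{y\in P,\ |s|\le L\varepsilon\}.\tag{3.7}$$
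Cutting off $\partial_{y_i}$ near $P$ gives a field $Y_i$ of scale $r$. Write $q_i=\Phi_{Y_i}/\Phi$, and note that $\int_Pa_r^2\lesssim r^{d-3}$. We treat the direction of $\nabla c$, its length, and the sign of $p(c)$ in turn.

*Direction.* On $P^*$ we have
$$\partial_ic+\partial_ih\,\partial_zc=(q_i+\partial_ih)\Phi+O(a_r).$$
The left-hand side vanishes on $\Gamma$. With (2.14) this gives $|\overline{q_i}+\partial_ih|\lesssim\varepsilon(a_r+\overline{|\nabla q_i|})$. Apply (2.15) with $Z=q_i$ times a cutoff, and use (3.5). This gives $\int_{P^*}|q_i-\overline{q_i}|^2d\nu\lesssim\varepsilon^2r^{d-3}$. Hence
$$\varepsilon\int_{P^*}|\nabla c-\Phi\nabla s|^2\lesssim\varepsilon^2Lr^{d-3}.$$
Since $\Phi>0$ and $\nabla s/|\nabla s|=n+O(|s|)$, the same bound holds for $\varepsilon\int_{P^*}\big|\nabla c-|\nabla c|n\big|^2$.

*Length.* The discrepancy $D=\frac\varepsilon2|\nabla c|^2-\varepsilon^{-1}f(c)$ satisfies
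$$\nabla D=\varepsilon(\nabla^2c\,\nabla c-\Delta c\,\nabla c)-\mu\nabla c .$$
Put $Y_d=\xi$ and $q_d=1$. Up to $O(|\nabla c|^2)$, the bracket is a combination with bounded coefficients of the components of
$$Y_ic\,\nabla(Y_lc)-Y_lc\,\nabla(Y_ic)=\Phi^2(q_i\nabla q_l-q_l\nabla q_i)+O\big(\varepsilon^{-1}(\gamma+a_r)a_r\big).$$
Moreover $|D|\lesssim1$ at $s=L\varepsilon$. Integrating in $z$, we obtain
$$\sup_{|s|\le L\varepsilon}|D|\lesssim\sum_i\int_{|s|\le L\varepsilon}\varepsilon\Phi^2|\nabla q_i|\,dz+a_r+L\varepsilon a_r^2 .$$
By (3.5), the integral of the right-hand side over $P$ is $O(Lr^{d-2})$. Thus
$$\varepsilon^{-1}\int_{P^*}\big(\varepsilon|\nabla c|-|p(c)|\big)^2\le2\int_{P^*}|D|\lesssim\varepsilon L^2r^{d-2}.$$

*Sign.* We have $\partial_zc=\Phi+\psi_\xi\ge-Ca$, and $|c\mp1|\lesssim\varepsilon a$ at $s=\pm L\varepsilon$. Hence $|c|\le1+CL\varepsilon a$ on $P^*$, and
$$\varepsilon^{-1}\int_{P^*}\big(|p(c)|-p(c)\big)^2\lesssim\varepsilon^2L^3r^{d-3}.$$
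Since $\varepsilon\le r$, the three bounds give (3.7).

*Ad 2.* We may assume that $h_j$ converges uniformly. By Lemma 3.4 with fixed $r$, the gradients $\nabla h_j$ are equicontinuous at interior points. For $d=3$, the derivatives $\partial_2h_j$ are equicontinuous at boundary points as well, because $\partial_{y_2}$ is tangential. We claim that
$$y_j\to y_\infty\in\partial\Sigma\quad\Longrightarrow\quad n_j(y_j)\cdot N\to\cos\alpha,\tag{3.8}$$
where $N$ is taken at the limit point of $(y_j,h_j(y_j))$.

It suffices to argue along subsequences. Let $r_j$ be the first coordinate of $y_j$. If $r_j\lesssim\varepsilon_j$, then (3.8) follows from Lemma 3.2. Otherwise we may assume $\varepsilon_j/r_j\to0$. Let $y_j^0$ be the foot point of $y_j$ on $\partial\Sigma$, and put
$$\tilde h_j(y)=\frac{h_j(y_j^0+r_jy)-h_j(y_j^0)}{r_j}.$$
By Lemma 3.4 at scales comparable to $r_j$, a subsequence converges in $C^1_{\rm loc}(\{y_1>0\})$ to a Lipschitz function $\tilde h$. For $d=3$, $\partial_2\tilde h$ is constant. So $\nabla\tilde h$ depends only on $y_1$.

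Use (3.4) with the test function $\eta((y-y_j^0)/r_j)$, where $\eta\in C_c^\infty(\{y_1\ge0\})$. The right-hand side is $o(r_j^{d-2})$ by (3.3). The term containing $\mu$ is $O(r_j^{3(d-1)/4})=o(r_j^{d-2})$ by (2.4). Let $\mathbf A$ be the gradient of $A$ in its last argument. With $y,z$ frozen at the limit point, we obtain
$$\int_{\{y_1>0\}}\mathbf A(\nabla\tilde h)\cdot\nabla\eta+\partial_zA_0\int_{\{y_1=0\}}\eta=0 .$$
Thus $\mathbf A_1(\nabla\tilde h)=\partial_zA_0$ for all $y_1>0$. This is the natural boundary condition of (2.1), that is, Young's law for the slope $\nabla\tilde h$. Since $\nabla h_j(y_j)=\nabla\tilde h_j(e_1)$, (3.8) follows.

At a boundary point, a unit vector $n$ with $n\cdot\xi>0$ is determined by $n\cdot N$ and, if $d=3$, by the ratio $n\cdot\partial_{y_2}/n\cdot\xi=-\partial_2h$. Hence $\nabla h_j$ is equicontinuous on all of $\Sigma$, and the Arzelà–Ascoli theorem applies. The remaining assertions follow from (3.8), (3.3) and (2.9). ∎

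## 4 Proof of Main Result

### 4.1 Preparations

We first apply the spectral estimate to the time derivative.

**Proposition 4.1.** *Let $c$ solve (1.1)–(1.2) and be a $\Lambda$-layer throughout a time interval. Put $u=\partial_tc$. At almost every time in this interval,*
$$\|\overline Z\|_2+\big\|\sup\nolimits_z|\nabla\mu|\big\|_{L^2(\Sigma)}\lesssim1+\|u\|_{X_\varepsilon}^{1/3}+\varepsilon^{1/2}\|u\|_{X_\varepsilon},\tag{4.1}$$
$$\frac d{dt}\|\nabla\mu\|_2^2+\frac12\|u\|_{X_\varepsilon}^2\le C.\tag{4.2}$$

*Proof.* We have $\|u\|_{-1}\le\|\nabla\mu\|_2\lesssim1$. The bound on $\overline Z$ is (2.16) with $\ell=\max\{4\Lambda\varepsilon,\frac12(1+\|u\|_{X_\varepsilon})^{-2/3}\}$.

Now represent the solution of $\Delta\mu=\widehat Z\Phi+u^\perp$ by the Neumann function. The first source is a superposition of single layers on the graphs $z=h+s$, $|s|\le1$, with densities $O(\varepsilon^{-1}e^{-|s|/(C\varepsilon)}|\overline Z|)$. By Lemma 2.1 and Minkowski's inequality it contributes $C\|\overline Z\|_2$ to (4.1). By $H^2$ regularity, (2.4) and (2.15), the second source contributes $C\|u^\perp\|_2\lesssim\varepsilon^{1/2}\|u\|_{X_\varepsilon}$. This proves (4.1).

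The quantity $G$ of Theorem 2.6 is bounded both by a multiple of (4.1) and by $C\varepsilon^{-1/2}$. Therefore
$$G\lesssim1+\|u\|_{X_\varepsilon}^{1/3}+\min\{\varepsilon^{1/2}\|u\|_{X_\varepsilon},\varepsilon^{-1/2}\}\lesssim1+\|u\|_{X_\varepsilon}^{1/2}.$$
So $Q(u,u)\ge\frac12\|u\|_{X_\varepsilon}^2-C(1+\|u\|_{X_\varepsilon}^{3/2})$, and (2.5) gives (4.2). ∎

Suppose a sequence is well prepared for a graph $\Gamma$ with $|h|<1$. Directly from the definitions, it eventually consists of $\Lambda$-layers whenever
$$\Lambda>\limsup\big(E_\varepsilon+\|\nabla\mu_\varepsilon\|_2\big)\qquad\text{and}\qquad p(1-\beta)\min_\Gamma n\cdot\xi>1/\Lambda.\tag{4.3}$$
Conversely, if it consists of $\Lambda$-layers, then the non-strict versions of (4.3) hold. For the second one, evaluate on the level $c=1-\beta$.

**Proposition 4.2.** *For every collar and every $\Lambda$ there are $\tau,\varepsilon_1>0$ with the following property. If $\varepsilon\le\varepsilon_1$ and $c_\varepsilon(t_0)$ is a $\Lambda$-layer with $|h|\le\frac12$, then $c_\varepsilon(t)$ is a $2\Lambda$-layer for all $t\in[t_0,t_0+\tau]$.*

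*Proof.* Suppose not, and normalize $t_0=0$. By continuity in time there are $\varepsilon_j\to0$, solutions $c_j$ and times $t_j'<t_j''\to0$ with these properties. The function $c_j$ is a $2\Lambda$-layer on $[0,t_j']$ but not at $t_j''$. Between $t_j'$ and $t_j''$ it changes by at most $1/j$ in $C^1(\overline\Omega)$, and $\|\nabla\mu_j\|_2$ changes by at most $1/j$.

By Theorem 3.1, a subsequence of $c_j(0)$ is well prepared for a graph $\Gamma$ with $|h|\le\frac12$ and $p(1-\beta)\min n\cdot\xi\ge1/\Lambda$. Since $\|c_j(t_j')-c_j(0)\|_{-1}\lesssim t_j'$, Theorem 3.1 shows that $c_j(t_j')$ is well prepared for the same $\Gamma$. Hence so is $c_j(t_j'')$. By (2.5) and (4.2), the upper limit of $E_{\varepsilon_j}+\|\nabla\mu_j\|_2$ at the times $t_j''$ is at most $\Lambda$. So (4.3) holds with $2\Lambda$, and $c_j(t_j'')$ is eventually a $2\Lambda$-layer. This is a contradiction. ∎

Return to the solutions $c_\varepsilon$ of Theorem 1.3. Call $[t_1,t_2]$ *good* if, for one collar and one $\Lambda$, the function $c_\varepsilon(t)$ is a $\Lambda$-layer for all $t\in[t_1,t_2]$ and all small $\varepsilon$. We write $h_\varepsilon$ and $\chi_\varepsilon$ for its height function and its sign. On a good interval, (4.2) gives
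$$\int_{t_1}^{t_2}\|\partial_tc_\varepsilon\|_{X_\varepsilon}^2\,dt\lesssim1.\tag{4.4}$$

**Proposition 4.3.** *On a good interval, every sequence $\varepsilon\to0$ has a subsequence along which $h_\varepsilon\to h$ in $C([t_1,t_2];C^1(\Sigma))$ and $\mu_\varepsilon\rightharpoonup\mu$ weakly-$*$ in $L^\infty(t_1,t_2;H^1)$. The limit is a strong solution. It satisfies (1.5) and $\frac d{dt}\mathcal E(\Gamma_t)=-\|\nabla\mu\|_2^2$.*

*Proof.* The functions $c_\varepsilon$ are bounded, and uniformly Lipschitz in time with values in $(H^1)'$. A subsequence converges in $C([t_1,t_2];(H^1)')$ to some $\chi$, and $\mu_\varepsilon$ converges weakly-$*$. If $t_\varepsilon\to t$, Theorem 3.1 shows that $h_\varepsilon(t_\varepsilon)$ converges in $C^1$ to the height function $h(t)$ determined by $\chi(t)$. Hence $h$ is continuous and the convergence is uniform. In particular $c_\varepsilon\to\chi$ in $C([t_1,t_2];L^2)$. The first identity in (1.6) follows from (1.1), and (1.7) follows from (3.2).

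Write $\partial_tc_\varepsilon=\widehat Z\Phi+u^\perp$. By (4.4) and (2.15), $u^\perp\to0$ in $L^2$, and we may assume $\overline Z\rightharpoonup Z_0$ in $L^2(t_1,t_2;H^1(\Sigma))$. By (4.1), $Z_0\in L^6(t_1,t_2;L^2(\Sigma))$. We have $\Phi\lesssim\gamma$ and $\Phi=\partial_zc_\varepsilon+O(\varepsilon^{-1/2})$ for $|s|\le1$. So for smooth $w$,
$$\int\zeta\Phi wJ\,dz\to2(wJ)|_{z=h}\qquad\text{uniformly in }(y,t).$$
It follows that $\frac d{dt}\int\chi w=2\int_\Sigma Z_0\,(wJ)|_{z=h}$. Choosing $wJ$ independent of $z$ for $|z|\le2$ shows that $\partial_th=-Z_0$. This gives the second identity in (1.6), with $V=(n\cdot\xi)\,\partial_th$.

Since $\partial_th\in L^2(t_1,t_2;H^1(\Sigma))$, we may use it in (2.3). This yields $\frac d{dt}\mathcal E(\Gamma_t)=-2\int_{\Gamma_t}\mu V=-\|\nabla\mu\|_2^2$. ∎

**Proposition 4.4.** *Let $[t_1,t_2]$ be good. Let $(\Gamma_t,\mu)$ be a strong solution on it that is a graph with $|h|<2$ in the same collar. Then (1.9) holds on $[t_1,t_2]$, with $t_1$ as initial time.*

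*Proof.* The mass difference $m_\varepsilon=\int(c_\varepsilon-\chi)$ is constant in time. Let $P_0$ subtract the mean, let $\Delta_N$ be the Neumann Laplacian, and put
$$F=\tfrac12\|\nabla\Delta_N^{-1}P_0(c_\varepsilon-\chi)\|_2^2,\qquad\eta=h_\varepsilon-h .$$
By (1.1), (1.6) and Lemma 2.3,
$$F'=-\int_\Omega(\mu_\varepsilon-\mu)P_0(c_\varepsilon-\chi)=2\int_\Sigma\int_h^{h_\varepsilon}(\mu_\varepsilon-\mu)J\,dz\,dy+O(\varepsilon+|m_\varepsilon|).$$
Freeze $\mu_\varepsilon J$ at $z=h_\varepsilon$ and $\mu J$ at $z=h$. The error is at most a constant times
$$\big\|\sup\nolimits_z(|\mu_\varepsilon|+|\nabla\mu_\varepsilon|+|\mu|+|\nabla\mu|)\big\|_{L^2(\Sigma)}\|\eta\|_4^2\lesssim\big(M+\varepsilon^{1/2}\|\partial_tc_\varepsilon\|_{X_\varepsilon}\big)\|\eta\|_2\|\eta\|_{H^1}.$$
Here $M=1+\|\partial_tc_\varepsilon\|_{X_\varepsilon}^{1/3}+\|V\|_{L^2(\Gamma_t)}$, and we used (4.1), Lemma 2.1 and (2.4). By (4.4) and Definition 1.1, $\int M^3\,dt\lesssim1$.

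The frozen terms are handled by (3.1), (2.3) and (2.2). Since $\eta$ is bounded, Young's inequality gives
$$F'+\frac{c_1}2\|\eta\|_{H^1}^2\lesssim M^2\|\eta\|_2^2+\varepsilon\|\partial_tc_\varepsilon\|_{X_\varepsilon}^2+\varepsilon|\log\varepsilon|^4+|m_\varepsilon|.\tag{4.5}$$

For $0<\ell\le\frac12$, test $\chi_\varepsilon-\chi$ with
$$w=\eta(y)\big(1-\ell^{-1}\operatorname{dist}(z,[h,h_\varepsilon])\big)_+,$$
where $[h,h_\varepsilon]$ is the segment between the two heights. Then $|\int(\chi_\varepsilon-\chi)w|\gtrsim\|\eta\|_2^2$. The gradient of $\eta$ is bounded, so $|\eta||\nabla\eta|^2\lesssim\ell|\nabla\eta|^2+\ell^{-1}\eta^2$. Hence $\|w\|_{H^1}^2\lesssim\ell\|\eta\|_{H^1}^2+\ell^{-1}\|\eta\|_2^2$, and therefore
$$\|\eta\|_2^2\lesssim\ell^2\|\eta\|_{H^1}^2+\ell^{-1}\|\chi_\varepsilon-\chi\|_{-1}^2\lesssim\ell^2\|\eta\|_{H^1}^2+\ell^{-1}(F+\varepsilon^2+m_\varepsilon^2).$$
Take $\ell$ to be a small multiple of $1/M$ and insert this into (4.5). Gronwall's inequality with the integrable weight $M^3$, together with (4.4), bounds $\sup F+\int\|\eta\|_{H^1}^2dt$ by the right-hand side of (1.9). Finally, $\|c_\varepsilon-\chi\|_{-1}^2\lesssim F+m_\varepsilon^2$ and $\|c_\varepsilon-\chi\|_1\lesssim\varepsilon+\|\eta\|_1$. ∎

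### 4.2 Proof of Theorem 1.3

Let $T_*$ be the supremum of all $T$ such that $[0,T]$ is a finite union of good intervals. By (4.3) and Proposition 4.2, $T_*>0$.

*Step 1: Convergence before $T_*$.* Let $[t_1,t_2]$ be good, and suppose that $c_\varepsilon(t_1)$ converges in $(H^1)'$. Proposition 4.3 gives a strong solution on $[t_1,t_2]$ as a subsequential limit. Proposition 4.4 shows that the whole family converges to it, with the estimate (1.9).

Consider another strong solution that agrees with this one at some $t'\in[t_1,t_2)$. For a short time after $t'$ it is a graph with $|h|<2$ in the same collar. By Proposition 4.4 it is also the limit of $c_\varepsilon$ there, so the two agree. The potential is determined by the interfaces through (1.6) and (1.7).

By induction over good intervals we obtain a strong solution on $[0,T]$ for each $T<T_*$. Every strong solution starting from $\Gamma_0$ coincides with it on the common part of their intervals. On $[0,T]$, estimate (1.8) follows from Lemma 2.3. The $C^1$ convergence and (1.5) follow from Proposition 4.3, and the convergence of the energies follows from (3.2). The two energy identities then give
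$$\int_{t_1}^{t_2}\|\nabla\mu_\varepsilon\|_2^2\,dt\to\int_{t_1}^{t_2}\|\nabla\mu\|_2^2\,dt\qquad\text{for }0\le t_1<t_2<T_*.\tag{4.6}$$
Hence $\nabla\mu_\varepsilon$ converges strongly.

*Step 2: $T_*>T_0$.* Suppose that $T_*\le T_0$, and let $M_0=\|\nabla\mu\|_{L^\infty(0,T_0;L^2)}$ for the given solution. Choose a collar in which $\Gamma_{T_*}$ is a graph with $|h|<\frac12$. Then choose $\Lambda$ with
$$\Lambda>\limsup E_\varepsilon(c_{0,\varepsilon})+M_0+1,\qquad p(1-\beta)\min_{\Gamma_{T_*}}n\cdot\xi>1/\Lambda .$$
Let $\tau$ be given by Proposition 4.2. Pick $t_1<t_2<T_*$ with $T_*-t_1<\tau$, so close to $T_*$ that both conditions on $\Gamma_{T_*}$ also hold for $\Gamma_t$, $t\in[t_1,t_2]$.

By (4.6), for small $\varepsilon$ there is $t_\varepsilon\in[t_1,t_2]$ with $\|\nabla\mu_\varepsilon(t_\varepsilon)\|_2\le M_0+1$. Along any sequence with $t_\varepsilon\to t$, Step 1 and Theorem 3.1 show that $c_\varepsilon(t_\varepsilon)$ is well prepared for $\Gamma_t$. By (4.3), $c_\varepsilon(t_\varepsilon)$ is therefore a $\Lambda$-layer in the new collar, with $|h|\le\frac12$, for all small $\varepsilon$.

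Proposition 4.2 now shows that $[t_2,t_1+\tau]$ is good. Since $t_1+\tau>T_*$, this contradicts the definition of $T_*$. Hence $T_0<T_*$, and Step 1 gives all assertions on $[0,T_0]$. ∎

## A Matched Asymptotics for the Initial Values

We prove the statement in Remark 1.4. Let $\Gamma_0$ be a $C^\infty$ interface satisfying (1.5). Let $d_0\in C^\infty(\overline\Omega)$ have the sign of $\chi_0$ off $\Gamma_0$ and agree near $\Gamma_0$ with the signed distance to a smooth extension of $\Gamma_0$. Put $\rho=d_0/\varepsilon$ and $\theta_0=\tanh$. We write $F=O^*(b)$ if $|F|+\varepsilon|\nabla F|\lesssim b$.

### A.1 Expansion at the Interface

We use the first order ansatz of [12, 4]. For our potential $f''(\theta_0)=4-6\theta_0'$, so the corrector can be taken constant in $\rho$. Set
$$c^{(1)}=\theta_0(\rho)+\tfrac\varepsilon4\lambda,\qquad\lambda=-\tfrac23\Delta d_0 .$$
Its chemical potential is
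$$-\theta_0'\Delta d_0+\lambda\big(1-\tfrac32\theta_0'\big)+O^*(\varepsilon)=\lambda+O^*(\varepsilon).$$

### A.2 Correction at the Wall

By (1.5) and transversality, $\partial_Nd_0-\cos\alpha=b\,d_0$ on $\partial\Omega$ for a smooth function $b$. Hence $\varepsilon\partial_Nc^{(1)}-\cos\alpha\,p(c^{(1)})=\varepsilon R$ on $\partial\Omega$, where
$$R=b\rho\,\theta_0'(\rho)+\tfrac12\lambda\theta_0(\rho)\cos\alpha+\varepsilon\big(\tfrac14\partial_N\lambda+\tfrac1{16}\lambda^2\cos\alpha\big).$$
Let $r$ be the distance to $\partial\Omega$ and $\pi$ the nearest point projection. With a small fixed $r_1>0$, put
$$c_{0,\varepsilon}=c^{(1)}+\varepsilon v,\qquad v=(v_0\circ\pi)\,e^{-2r/\varepsilon}\zeta(r/r_1).$$
The boundary condition $\varepsilon\partial_Nc_{0,\varepsilon}+g'(c_{0,\varepsilon})=0$ is equivalent to the pointwise equation
$$R+2\big(1+c^{(1)}\cos\alpha\big)v_0+\varepsilon\cos\alpha\,v_0^2=0\qquad\text{on }\partial\Omega .$$
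Since $|\cos\alpha|<1$, this equation has a bounded root for small $\varepsilon$. The root is a smooth function of $(\rho,x)$ with uniformly bounded derivatives, and every derivative involving $\rho$ is $O(e^{-|\rho|})$. The chemical potential of $c_{0,\varepsilon}$ is therefore
$$\lambda+(-\varepsilon^2\Delta+4)v-6\theta_0'(\rho)v+O^*(\varepsilon)=\lambda+O^*\big(\varepsilon+e^{-\operatorname{dist}(\cdot,\partial\Gamma_0)/(C\varepsilon)}\big).$$
The contact line has codimension two, so this function is bounded in $H^1(\Omega)$.

Finally, $c_{0,\varepsilon}=\theta_0(\rho)+O^*(\varepsilon)$. This gives the energy bound and the remaining conditions of Definition 1.2. With (2.4) it also gives $\|c_{0,\varepsilon}-\chi_0\|_{-1}\lesssim\varepsilon$. ∎
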